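\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[hidelinks]{hyperref}

\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{\bfseries Simulating Hubbard and Quantum Spin Models in Polynomial Time under a Spectral Norm Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
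\maketitle

\begin{abstract}
Classical Ising models are computationally tractable once the \emph{spectral norm} of the coupling matrix is small relative to the temperature. For quantum systems with a sign problem, worst-case guarantees instead require small \emph{absolute row sums}, which can be larger by a factor of order $\sqrt n$ on $n$ sites. We show that the spectral norm suffices for fermion and spin systems whose on-site terms preserve a local parity and whose couplings are bilinear in odd operators. In particular, there is an absolute constant $c>0$ such that the Fermi--Hubbard partition function has a randomized polynomial-time approximation scheme for every hopping matrix $T$ with $\beta\|T\|\le c$, at every interaction strength and chemical potential. The result extends to complex couplings, local observables and short-time dynamics, and the threshold is optimal up to a constant factor for this class of systems unless $\mathsf{NP}=\mathsf{RP}$. The proof replaces each interacting site by a free site driven by bounded complex noise. A second layer of complex noise turns the resulting complex-weighted heat bath into an ordinary Markov chain, which we show to mix rapidly.
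\end{abstract}

\noindent{\it Keywords:} Approximate counting, Complex noise, Dobrushin condition, Hubbard model, Sign problem.

\section{Introduction}\label{sec:intro}

Computing the thermal and dynamical properties of interacting quantum systems is a basic task in condensed matter physics and chemistry, and a principal target for quantum computers. Classical Monte Carlo methods expand these quantities as sums over configurations. For fermions, frustrated magnets and real-time evolution, the weights are signed or complex, and their cancellations typically make the cost exponential in the system size. This sign problem is NP-hard in general \citep{troyer}. It is therefore important to know which conditions on a Hamiltonian guarantee an efficient classical algorithm.

The best understood condition is high temperature. Cluster expansions and interpolation in zero-free regions give classical algorithms when the inverse temperature $\beta$, multiplied by the total strength of the interactions at a site, is small \citep{harrow,mann,fast}. Similar results hold for short-time dynamics \citep{wild}. These arguments bound each coupling by its absolute value. For a system with all-to-all couplings $\pm n^{-1/2}$, they apply only when $\beta=O(n^{-1/2})$, although the natural temperature scale is of order one.

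For classical spins, this loss has been removed. The Ising model is tractable whenever the spectrum of its coupling matrix, including the factor $\beta$, lies in an interval of length less than one \citep{bauerschmidt,eldan}, and it is NP-hard beyond that threshold \citep{galanis}. \citet{vuong} studies the corresponding phase diagram for the transverse-field Ising model, which has no sign problem. The arguments behind the spectral condition decompose a probability measure into simpler probability measures, so they do not apply to complex weights.

A third line of work treats random quantum Hamiltonians, such as the Sachdev--Ye--Kitaev model and quantum $p$-spin glasses \citep{zlokapa,schmidhuber,naghdi}. It reaches constant temperatures in spite of unbounded row sums, but its guarantees hold with high probability over the disorder. This leaves a natural question: does a bound on the spectral norm make \emph{every} instance classically tractable, even with a sign problem and arbitrarily strong on-site interactions?

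We answer this question affirmatively for a class that contains the Fermi--Hubbard model, hard-core bosons and XY spin glasses. We first write the partition function as the expectation of a power of a determinant, with one independent complex random matrix per site. Two sites influence each other in this determinant through the \emph{square} of a resolvent entry. A spectral bound thus becomes a bound on the sum of the influences, which is a condition of Dobrushin type. The determinant is complex, so it cannot be sampled directly. However, it is holomorphic in the noise, and on holomorphic functions a complex weight can be imitated by a random complex rescaling of the argument. This gives a version of the complex heat bath of \citet{salcedo} whose convergence can be proved.

Our contributions are as follows.
\begin{enumerate}
\item \textbf{Polynomial Time under a Spectral Condition:} Below a constant threshold on the spectral norm, the partition function has no zeros and can be approximated to relative error $\varepsilon$ in polynomial time (Theorem~\ref{thm:main}). No assumption is made on geometry, degree, signs or randomness. To our knowledge, this is the first such guarantee for strongly interacting quantum systems with a sign problem.
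\item \textbf{Interactions as Bounded Complex Noise:} The time-ordered correlations of a parity-preserving site are exactly an average of Gaussian correlations. The random covariance is bounded independently of the on-site interaction and of the time step (Proposition~\ref{prop:site}).
\item \textbf{A Mixing Theorem for Complex Weights:} Under a Dobrushin-type condition on a holomorphic action, an explicit Markov chain computes complex-weighted expectations after $O(n\log(n/\varepsilon))$ updates (Theorem~\ref{thm:mixing}).
\item \textbf{Applications to Frustrated Models:} For the $\pi$-flux Hubbard model in dimension $d$, the range $\beta=O(1/d)$ given by row sums becomes $\beta=O(1/\sqrt d)$. For all-to-all hopping of bounded norm, $\beta=O(n^{-1/2})$ becomes $\beta=O(1)$. The same gains hold for evolution times.
\end{enumerate}

Section~\ref{sec:prelim} defines the models. Section~\ref{sec:procedure} constructs the algorithm, and Section~\ref{sec:theory} states its guarantees. Section~\ref{sec:applications} gives applications, and Section~\ref{sec:discussion} discusses limitations. Further related work and all proofs are in the Supplementary Material.

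\section{Notation and Preliminaries on Quantum Lattice Models}\label{sec:prelim}

\paragraph{Notation.} The spectral, Frobenius and trace norms are $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_1$. The symbol $\top$ denotes transposition without conjugation. For $\|E\|<1$ we set $\log\det(I-E)=-\sum_{k\ge1}\tr(E^k)/k$ and use this branch to define powers of the determinant. We write $\Tr$ for the trace of the whole system.

Running times count arithmetic operations on complex numbers, evaluations of elementary functions and draws of uniform random variables. Matrix exponentials and the logarithm above, both given by rapidly convergent series, are treated as polynomial-time numerical primitives.

\paragraph{The models.} There are $n\ge2$ sites. Each carries a space $\C^D$ and a parity operator, that is, a self-adjoint unitary. An operator on a site is \emph{even} if it commutes with the parity and \emph{odd} if it anticommutes with it. A sign $\chi$ distinguishes two cases.
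\begin{itemize}
\item For \emph{spins}, $\chi=1$, and operators on distinct sites commute.
\item For \emph{fermions}, $\chi=-1$, and each site is a Fock space with its particle-number parity. Odd operators on distinct sites anticommute, while even operators commute with all operators on other sites.
\end{itemize}
In both cases, $\Tr(X_1\cdots X_n)=\prod_i\tr X_i$ when $X_i$ acts on site $i$.

Fix odd operators $O_{i1},\dots,O_{iq}$ of norm at most one on each site. A \emph{coupling matrix} is a matrix $J\in\C^{nq\times nq}$ with $J^\top=\chi J$ whose $q\times q$ diagonal blocks $J_{ii}$ vanish. It defines
\[
W(J)=\sum_{i<j}W_{ij}(J),\qquad W_{ij}(J)=\sum_{a,b=1}^qJ_{ia,jb}\,O_{ia}O_{jb}.
\]
To treat thermal and real-time quantities together, we study
\begin{equation}\label{eq:Z}
\cZ=\Tr\left[B^{(1)}e^{W(J^{(1)})-A^{(1)}}\,B^{(2)}e^{W(J^{(2)})-A^{(2)}}\right],
\end{equation}
where $A^{(\ell)}=\sum_iA_i^{(\ell)}$ and $B^{(\ell)}=\prod_iB_i^{(\ell)}$, with $A_i^{(\ell)}$ and $B_i^{(\ell)}$ acting on site $i$.

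\begin{assumption}\label{ass:site}
The operators $A_i^{(\ell)}$ and $B_i^{(\ell)}$ are even, $A_i^{(\ell)}+(A_i^{(\ell)})^*\succeq0$, and $\|B_i^{(\ell)}\|\le1$. For some $\delta\in(0,1]$, every single-site trace
\[
z_i=\tr\left[B_i^{(1)}e^{-A_i^{(1)}}B_i^{(2)}e^{-A_i^{(2)}}\right]
\]
satisfies $|z_i|\ge\delta$.
\end{assumption}

For thermal partition functions, this holds with $\delta=1$ after each on-site Hamiltonian is shifted to have least eigenvalue zero. We put $\Lambda=\max_{i,\ell}\|A_i^{(\ell)}\|$. This quantity will affect the running time but not the admissible couplings.

\paragraph{Wick's formula.} Let $\eta_1,\eta_2,\dots$ be formal variables with $\eta_\mu\eta_\nu=\chi\,\eta_\nu\eta_\mu$. For a matrix with $\Gamma^\top=\chi\Gamma$, define a linear functional that sends $1$ to $1$, vanishes in odd degrees, and satisfies
\[
\langle\eta_{\mu_1}\cdots\eta_{\mu_{2p}}\rangle_\Gamma=\sum_{\text{pairings of }\{1,\dots,2p\}}\chi^{\#\text{crossings}}\prod_{\text{pairs }a<b}\Gamma_{\mu_a\mu_b}.
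\]
This is a hafnian for spins and a Pfaffian for fermions. We use the standard Gaussian identity
\begin{equation}\label{eq:wick}
\sum_{p\ge0}\frac{1}{p!}\left\langle\left(\tfrac12\eta^\top V\eta\right)^p\right\rangle_\Gamma=\det(I-\Gamma V)^{-\chi/2},\qquad V^\top=\chi V,\quad\|\Gamma\|\|V\|<1.
\end{equation}

\section{The Representation and Sampling Procedure}\label{sec:procedure}

\subsection{Replacing a Site by Complex Noise}

Let $M\ge2$ be a power of two. We divide each exponential in \eqref{eq:Z} into $M/2$ time slots, and set $\ell(s)=1$ for $s\le M/2$ and $\ell(s)=2$ otherwise. Let $K_{i,s}=\exp(-2A_i^{(\ell(s))}/M)$, multiplied on the left by $B_i^{(1)}$ if $s=1$ and by $B_i^{(2)}$ if $s=M/2+1$. These operators are even contractions. Define
\[
\cZ_M=\Tr(K_1Y_1\cdots K_MY_M),\qquad K_s=\prod_iK_{i,s},\qquad Y_s=\sum_{\mathcal M}\ \prod_{\{i<j\}\in\mathcal M}\frac2MW_{ij}(J^{(\ell(s))}),
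\]
where $\mathcal M$ ranges over all matchings of the sites, including the empty one. For a fixed system, $Y_s=I+2W(J^{(\ell(s))})/M+O(M^{-2})$. Hence $\cZ_M\to\cZ$ by the Lie product formula.

The correlations of site $i$ are the coefficients of a polynomial in $Mq$ formal variables,
\begin{equation}\label{eq:f}
f_i(\eta)=\frac1{z_i}\tr\prod_{s=1}^M\left[K_{i,s}\Big(I+M^{-1/2}\sum_{a=1}^q\eta_{s,a}O_{ia}\Big)\right].
\end{equation}
The factors are $D\times D$ matrices with polynomial entries, ordered by increasing $s$. Write $f_i^{(r)}$ for the part of degree $r$. It vanishes for odd $r$, because odd operators are traceless.

\begin{proposition}\label{prop:site}
Under Assumption~\ref{ass:site}, let $R=1100D^2q/\delta$. For each site there is a random complex $Mq\times Mq$ matrix $V_i$ such that $V_i^\top=\chi V_i$, $\|V_i\|_F\le R$, and
\[
\E\exp\left(\tfrac12\eta^\top V_i\eta\right)=f_i(\eta)
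\]
in every degree. It can be sampled in time polynomial in $M$, $D$ and $q$.
\end{proposition}

The bound $R$ depends on neither $M$ nor $\Lambda$. Complex values are essential. For spins, for instance, $f_i$ is a polynomial, so all moments of $V_i$ of sufficiently high order must vanish. Random phases make this possible.

\subsection{A Determinantal Formula}

Let $\bJ$ be the matrix with entries
\[
\bJ_{(i,s,a),(j,s',b)}=2\cdot\mathbf 1\{s=s'\}\,J^{(\ell(s))}_{ia,jb},
\]
viewed as an $n\times n$ array of blocks $\bJ_{ij}$ of size $Mq$.

\begin{proposition}\label{prop:det}
Let $V=\diag(V_1,\dots,V_n)$ have independent blocks given by Proposition~\ref{prop:site}. If $R\|\bJ\|<1$, then
\[
\cZ_M=\Big(\prod_iz_i\Big)\,\E\det(I-\bJ V)^{-\chi/2}.
\]
\end{proposition}

Normalize by setting $\xi_i=V_i/R$ and $\bL=R\bJ$. Then $\cZ_M/\prod_iz_i=\E e^{S(\xi)}$, where
\begin{equation}\label{eq:S}
S(x)=-\frac\chi2\log\det(I-\bL X),\qquad X=\diag(x_1,\dots,x_n).
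\end{equation}
Here $x_i$ ranges over the matrices with $x_i^\top=\chi x_i$, equipped with the Frobenius norm.

\subsection{Sampling with a Complex Heat Bath}\label{sec:chain}

The sampler applies in a more general setting. Let $\xi_1,\dots,\xi_n$ be independent random vectors of norm at most one in finite-dimensional complex normed spaces. Let $\Omega$ be the product of the closed balls of radius $4$ in these spaces, and let $S$ be holomorphic near $\Omega$. We write $x^{i\leftarrow v}$ for $x$ with its $i$th coordinate replaced by $v$.

A heat-bath update of site $i$ should reweight the law of $\xi_i$ by the complex number
\begin{equation}\label{eq:r}
r_i(x,v)=\frac{\exp S(x^{i\leftarrow v})}{\E\exp S(x^{i\leftarrow\xi_i})}.
\end{equation}
The next lemma transfers this weight to the argument of the test function.

\begin{lemma}\label{lem:circle}
For $|r|\le3/2$, the function $k_r(\zeta)=1+2\re\{r/(\zeta-1)\}$ is a probability density with respect to the uniform distribution on $|\zeta|=4$. If $\zeta$ has this density and $g$ is holomorphic near the closed disc of radius $4$, then
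\[
\E g(\zeta)=g(0)+r\{g(1)-g(0)\}.
\]
\end{lemma}

One step of the \emph{complex heat bath for $S$} from $x\in\Omega$ is as follows. Choose $i$ uniformly, draw a fresh copy of $\xi_i$, draw $\zeta$ from $k_r$ with $r=r_i(x,\xi_i)$, and move to $x^{i\leftarrow\zeta\xi_i}$. Since $\E r_i(x,\xi_i)=1$, the terms $g(0)$ cancel on average, and holomorphic functions see exactly the desired reweighting. The new coordinate is always built from fresh noise, so the chain stays in $\Omega$.

To estimate $\log\E e^{S(\xi)}$, we draw $t$ uniformly from $[0,1]$, run the heat bath for $tS$ from $x=0$, and record $S$ at the final state. The output is the average over independent runs. The denominator in \eqref{eq:r} is replaced by a sample mean.

\section{Theoretical Analysis}\label{sec:theory}

The procedure has three sources of error: the finite length of the chain, the time discretization, and Monte Carlo averaging. We treat the first two below and then combine them with the third.

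\subsection{Convergence of the Complex Heat Bath}

Write $\Delta_i^vf(x)=f(x^{i\leftarrow v})-f(x)$ and $\Lip(f)=\sup_{i,x,v}|\Delta_i^vf(x)|$. Here $x\in\Omega$, and $v$ ranges over the ball of radius $4$.

\begin{theorem}\label{thm:mixing}
In the setting of Section~\ref{sec:chain}, suppose that
\begin{equation}\label{eq:dobrushin}
\Lip(S)\le\frac1{10},\qquad\sup_{j,x,v'}\ \sum_{i\ne j}\sup_v\left|\Delta_i^v\Delta_j^{v'}S(x)\right|\le\frac12.
\end{equation}
Then $\E e^{S(\xi)}\ne0$, and the complex heat bath $(x^{(m)})_{m\ge0}$ is well defined. For every initial state and every $f$ holomorphic near $\Omega$, the ratio $\pi(f)=\E[f(\xi)e^{S(\xi)}]/\E e^{S(\xi)}$ satisfies
\[
\left|\E f(x^{(m)})-\pi(f)\right|\le n\,e^{-m/(2n)}\Lip(f).
\]
In particular, $|\pi(f)|\le\sup_\Omega|f|$.
\end{theorem}

For the action \eqref{eq:S}, condition \eqref{eq:dobrushin} follows from a spectral bound.

\begin{assumption}\label{ass:norm}
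The coupling matrices satisfy $\|J^{(1)}\|,\|J^{(2)}\|\le\theta:=10^{-6}\,\delta\,D^{-2}q^{-3/2}$.
\end{assumption}

\begin{proposition}\label{prop:spectral}
Under Assumption~\ref{ass:norm}, $\|\bL\|\le1/100$, and the function \eqref{eq:S} is holomorphic near $\Omega$ and satisfies \eqref{eq:dobrushin} for every $M$.
\end{proposition}

Condition \eqref{eq:dobrushin} then also holds for $tS$ with $t\in[0,1]$. Let $\pi_t$ be the corresponding functional. Since $\pi_t(S)$ is the logarithmic derivative of $\E e^{tS(\xi)}$ and $S(0)=0$,
\begin{equation}\label{eq:Phi}
\Phi_M:=\int_0^1\pi_t(S)\,dt\qquad\text{satisfies}\qquad e^{\Phi_M}=\frac{\cZ_M}{\prod_iz_i},\qquad|\Phi_M|\le\frac n{10}.
\end{equation}
As a function of $(J^{(1)},J^{(2)})$, it is continuous on the set in Assumption~\ref{ass:norm} and holomorphic in its interior.

\subsection{Error Analysis for the Time Discretization}

The usual Trotter estimates control an additive error, whereas a complex amplitude can be exponentially small. We therefore need a relative estimate.

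\begin{theorem}\label{thm:disc}
Under Assumptions~\ref{ass:site} and~\ref{ass:norm}, $\Phi_M$ converges to a limit $\Phi$ as $M\to\infty$ along powers of two. There is a constant $C=C(D,q,\delta)$ such that
\[
|\Phi_M-\Phi|\le\frac{Cn(1+\Lambda)}{\sqrt M}\qquad\text{whenever }M\ge C(1+\Lambda)^2.
\]
\end{theorem}

Combining these results gives our main theorem.

\begin{theorem}\label{thm:main}
Fix $D$, $q$ and $\delta$. Under Assumptions~\ref{ass:site} and~\ref{ass:norm}, the following hold.
\begin{enumerate}
\item We have $\cZ=e^\Phi\prod_iz_i\ne0$, where $|\Phi|\le n/10$ and $\Phi$ is holomorphic in the couplings for $\|J^{(\ell)}\|<\theta$.
\item For every $\varepsilon\in(0,1)$, a classical randomized algorithm returns $\widehat\Phi$ with $|\widehat\Phi-\Phi|\le\varepsilon$ with probability at least $0.9$. Its expected running time is polynomial in $n$, $1/\varepsilon$ and $1+\Lambda$.
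\end{enumerate}
\end{theorem}

Thus $e^{\widehat\Phi}\prod_iz_i$ approximates $\cZ$, including its phase, to relative error at most $e^\varepsilon-1$. As usual, the failure probability can be reduced at logarithmic cost by taking medians of the real and imaginary parts.

\begin{remark}[The threshold has the optimal order]
\citet{galanis} prove that, for every $\gamma>1$, it is NP-hard to approximate $\sum_{y\in\{\pm1\}^n}\exp(y^\top Jy/2)$ for real symmetric $J$ with $\lambda_{\max}(J)-\lambda_{\min}(J)\le\gamma$. Centering the spectrum and deleting the diagonal changes this sum by a known factor and gives $\|J\|\le\gamma$. The result is an instance of \eqref{eq:Z} with $D=2$ and $q=\delta=1$. For these parameters, $\theta$ therefore cannot be replaced by a constant larger than one unless $\mathsf{NP}=\mathsf{RP}$.
\end{remark}

\begin{remark}[Parity is needed for the absence of zeros]
Take qubits with parity $\sigma^x$, and let $W=u\,\sigma^z_1\sum_{j\ge2}\sigma_j^z$. Let $B_j^{(1)}=(I+\sigma_j^z)/2$ for $j\ge2$, and let all other ingredients be trivial. Only the evenness of $B_j^{(1)}$ fails. Then $\cZ=2\cosh\{(n-1)u\}$ vanishes at $u=\ii\pi/(2n-2)$, where $\|J^{(1)}\|=\pi/(2\sqrt{n-1})\to0$.
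\end{remark}

\section{Applications}\label{sec:applications}

\subsection{Thermal States and Short-Time Dynamics}

\begin{corollary}\label{cor:physical}
Fix $D$ and $q$, and put $c=10^{-7}D^{-2}q^{-3/2}$. Let $H=\sum_iH_i+W(J)$ be Hermitian, where the $H_i$ are arbitrary even Hermitian on-site terms. Let $Q$ be a product of even operators of norm at most one on $k$ distinct sites. A classical randomized algorithm computes the following.
\begin{enumerate}
\item If $\beta\ge0$ and $\beta\|J\|\le c$: the partition function $\Tr e^{-\beta H}$, to relative error $\varepsilon$.
\item Under the same condition: the thermal expectations of $Q$ and of $O_{ia}O_{jb}$ for $i<j$, to additive error $\varepsilon$.
\item If $t$ is real and $|t|\|J\|\le c$: the expectation $\Tr(\rho\,e^{\ii tH}Qe^{-\ii tH})$, to additive error $\varepsilon$, for any product $\rho$ of even single-site density matrices.
\end{enumerate}
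The expected running time is polynomial in $n$, $1/\varepsilon$, $2^k$, and $\beta\max_i\|H_i\|$ or $|t|\max_i\|H_i\|$.
\end{corollary}

\subsection{Frustrated Hubbard and Spin Models}

\paragraph{The Fermi--Hubbard model.} For a Hermitian matrix $T$ with zero diagonal, consider
\[
H=\sum_{i\ne j}\sum_{\sigma\in\{\uparrow,\downarrow\}}T_{ij}c_{i\sigma}^\dagger c_{j\sigma}+\sum_i\left\{U_in_{i\uparrow}n_{i\downarrow}-\mu_i(n_{i\uparrow}+n_{i\downarrow})\right\}.
\]
Here $D=q=4$. With the creation operators listed first, each spin component has the coupling matrix $\left(\begin{smallmatrix}0&T\\-T^\top&0\end{smallmatrix}\right)$, so $\|J\|=\|T\|$. Corollary~\ref{cor:physical} applies whenever $\beta\|T\|$ is below an absolute constant, for all real $U_i$ and $\mu_i$.

On a $d$-dimensional torus of even side length at least four, give the edge from $y$ in direction $k$ the hopping amplitude $(-1)^{y_1+\dots+y_{k-1}}$. This is the $\pi$-flux model. The hopping matrices in different directions anticommute and have norm at most $2$. Hence $\|T\|\le2\sqrt d$, while the absolute row sums equal $2d$.

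For an all-to-all example, let $T$ be a symmetric Hadamard matrix divided by $\sqrt n$, with its diagonal deleted. Then $\|T\|\le2$, while the absolute row sums equal $(n-1)/\sqrt n$. Independent signs $T_{ij}=T_{ji}=\pm n^{-1/2}$ also give a bounded norm with high probability. The guarantee holds even if the on-site terms are chosen after seeing $T$.

\paragraph{XY spin glasses and hard-core bosons.} Take qubits with parity $\sigma^z$, odd operators $\sigma^x$ and $\sigma^y$, and $H_i=h_i\sigma_i^z$. Corollary~\ref{cor:physical} covers all two-body couplings between the $x$ and $y$ components, with a threshold independent of the fields $h_i$. Equivalently, it covers hard-core bosons with complex hopping and pairing amplitudes in an arbitrary potential.

\section{Discussion}\label{sec:discussion}

For the models considered here, a small spectral norm guarantees classical tractability in spite of the sign problem. At sufficiently high constant temperatures, and for sufficiently short constant times, the quantities in Corollary~\ref{cor:physical} with $k=O(\log n)$ therefore admit no superpolynomial quantum speedup.

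The result has several limitations. Our constant is very small and the running time is a polynomial of high degree. The gain over cluster expansions is thus asymptotic in the coordination number, and we make no claim of practical efficiency. The theorem does not cover couplings between even operators, such as density--density interactions. It also excludes the Heisenberg spin glass, since no parity makes all three Pauli matrices odd. In that case the single-site polynomial has cubic terms, and its Gaussian representation needs a random mean, whose effect on other sites our spectral estimates do not control. Finally, we estimate amplitudes and expectations, and do not sample measurement outcomes. These extensions, and a deterministic algorithm, are left for future work.

\clearpage
\noindent{\Large\bfseries Supplementary Material}
\setcounter{section}{0}
\setcounter{equation}{0}
\setcounter{lemma}{0}
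\renewcommand{\thesection}{S\arabic{section}}
\renewcommand{\theequation}{S\arabic{equation}}
\renewcommand{\thelemma}{S\arabic{lemma}}

\section{Further Related Work}

\paragraph{Hubbard models.} High-temperature analyticity, uniform in the on-site interaction, is classical on a fixed lattice \citep{ueltschi}. Recent algorithmic work concerns high temperature \citep{bakshi}, weak interactions \citep{chen} and models with Kramers symmetry \citep{rayudu}. Quantum Gibbs samplers for all-to-all systems are analyzed by \citet{bergamaschi}.

\paragraph{Complex noise.} Analytic test functions cannot distinguish a complex weight from a suitable probability law on a complexified space. This idea underlies the complex Langevin method \citep{parisi}, the positive representations of \citet{weingarten}, and the removal of Gaussian measurement error by imaginary noise \citep{stefanski}. Using a positive representation at each step of a Gibbs sampler was proposed and tested numerically by \citet{salcedo}. What Theorem~\ref{thm:mixing} adds is an update with a bounded state space and a sufficient condition for correctness and rapid mixing. Its contraction step is the argument of \citet{dobrushin}, in the form used for path coupling \citep{bubley}.

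\paragraph{Gaussian representations.} Writing a single-spin weight as a complex superposition of Gaussians is the starting point of the random-walk representation of \citet{brydges}. Positive expansions of fermionic states in Gaussian operators appear in \citet{corney}. Integrating out a Gaussian field and then using norm bounds on resolvents is the mechanism of the loop vertex expansion \citep{rivasseau}.

\section{Proofs of Results in Section~\ref{sec:procedure}}

\subsection{Proof of Proposition~\ref{prop:site}}

We drop the site index. Call $g$ a \emph{unit form} if $g=v^\top\eta$ with $\|v\|_2\le1$, or $g=\eta^\top E\eta$ with $\|E\|_F\le1$. In the second case we may assume $E^\top=\chi E$, since replacing $E$ by $(E+\chi E^\top)/2$ preserves the form and does not increase the norm.

For a dyadic interval $I$ of slots, let $|I|$ be its cardinality divided by $M$. Let $F_I$ be the product of the factors in \eqref{eq:f} over $s\in I$, and let $F_I^{(r)}$ be its part of degree $r$. Put
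\[
b=10D\sqrt q,\qquad w_r=\frac{b^r}{10D\,r\sqrt{r!}}\quad(r\ge1).
\]

\begin{lemma}\label{lem:dyadic}
Let $r\ge1$, and let $u,v\in\C^D$ have norm at most one. One can sample in polynomial time a product $g$ of unit forms, of total degree $r$, such that
\[
u^*F_I^{(r)}v=w_r|I|^{r/2}\,\E g.
\]
\end{lemma}

\begin{proof}
Every coefficient of $u^*F_I^{(r)}v$ has modulus at most $M^{-r/2}$, and there are at most $(qM|I|)^r$ of them. Since $w_1=\sqrt q$ and $w_2\ge q$, a single deterministic unit form suffices for $r\le2$.

For $r\ge3$ we use induction on the length of $I$. If $I$ is one slot, take $g=0$. Otherwise, let $I'$ and $I''$ be its halves, and let $e_1,\dots,e_D$ be the standard basis. Then
\begin{equation}\label{eq:split}
u^*F_I^{(r)}v=u^*F_{I'}^{(0)}F_{I''}^{(r)}v+u^*F_{I'}^{(r)}F_{I''}^{(0)}v+\sum_{k=1}^{r-1}\sum_{h=1}^D\left(u^*F_{I'}^{(k)}e_h\right)\left(e_h^*F_{I''}^{(r-k)}v\right).
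\end{equation}
The matrices of degree zero are contractions and can be absorbed into $u$ or $v$.

Select each of the first two terms with probability $2^{-r/2}$, and the term $(k,h)$ with probability $2^{-r/2}w_kw_{r-k}/w_r$. Apply the induction hypothesis to the selected term, using independent samples if it has two factors. With the remaining probability, return zero. By \eqref{eq:split}, the output has the required mean.

It remains to check that these probabilities sum to at most one. We have
\[
\frac{w_kw_{r-k}}{w_r}=\frac1{10D}\left(\frac1k+\frac1{r-k}\right)\binom rk^{1/2}.
\]
By the Cauchy--Schwarz inequality, the total probability is at most
\[
2^{1-r/2}+\frac1{10}\left\{\sum_{k=1}^{r-1}\left(\frac1k+\frac1{r-k}\right)^2\right\}^{1/2}\le\frac1{\sqrt2}+\frac{2\pi}{10\sqrt6}<1.
\]
The recursion visits each dyadic interval at most once, which gives the running time.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:site}]
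Fix $p\ge1$. Apply Lemma~\ref{lem:dyadic} to the full interval with $r=2p$ and $u=v=e_h$, where $h$ is uniform. Quadratic forms commute with all polynomials. We may therefore collect them and multiply the remaining linear forms in consecutive pairs, each of which gives a unit quadratic form. Moreover,
\[
\frac{Dw_{2p}}{|z|}\le\kappa_p:=\frac{b^{2p}}{\delta\,p!},
\]
because $(2p)!\ge(p!)^2$. Absorbing a scalar of modulus at most one into the first factor, we obtain random unit quadratic forms with
\[
f^{(2p)}=\kappa_p\,\E[g_1\cdots g_p].
\]

Independently, draw $(\omega_1,\dots,\omega_p)$ from the product of $p$ unit circles with density $1+\re(\omega_1\cdots\omega_p)$. The only nonconstant monomial in the $\omega_j$ with nonzero mean is $\omega_1\cdots\omega_p$, whose mean is $1/2$. Set
\[
Q_p=\frac{R_p}p\sum_{j=1}^p\omega_jg_j,\qquad R_p=2(2p^p\kappa_p)^{1/p}.
\]
Then, in every degree,
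\[
\E e^{Q_p}=1+\frac{R_p^p}{2p^p}\,\E[g_1\cdots g_p]=1+2^pf^{(2p)}.
\]

Now choose $p\ge1$ with probability $2^{-p}$, and define $V$ by $\frac12\eta^\top V\eta=Q_p$ and $V^\top=\chi V$. If $2p>M$, then $f^{(2p)}=0$ and we simply take $V=0$. Averaging over $p$ gives $1+\sum_{p\ge1}f^{(2p)}=f$. Finally, $2p^p/p!\le e^p$ implies
\[
\|V\|_F\le2R_p\le4e\,b^2/\delta\le1100D^2q/\delta.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:det}}

Give site $i$ its own variables $\eta_{i,s,a}$. A \emph{word} is a set of letters $(i,s,a)$ with at most one letter for each pair $(i,s)$, listed by increasing $s$ and then by increasing $i$. For a word $\mathbf w$, let $\eta_{\mathbf w}$ be the corresponding ordered monomial. Let $O_{\mathbf w,s}$ be the ordered product of the operators $O_{ia}$ over its letters in slot $s$. Define
\[
F=\sum_{\mathbf w}M^{-|\mathbf w|/2}\Tr(K_1O_{\mathbf w,1}\cdots K_MO_{\mathbf w,M})\,\eta_{\mathbf w}.
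\]

First, sort both the operators and the variables by site, preserving the order within each site. Exchanging two odd operators on different sites gives a factor $\chi$, and so does exchanging their variables. The even operators $K_{i,s}$ give no sign. All signs cancel and the trace factorizes, so $F=\prod_iz_if_i$.

Second, apply $\langle\cdot\rangle_{\bJ}$ to the definition of $F$. A pairing of nonzero weight joins only letters in the same slot, so pairs in different slots do not cross. Within a slot, the letters belong to distinct sites. The factor $\chi^{\#\text{crossings}}$ is therefore exactly the sign needed to rearrange their operators into adjacent pairs. After summing over its two operator indices, each pair $i<j$ contributes $2W_{ij}(J^{(\ell(s))})/M$. Slot $s$ thus contributes $Y_s$, and $\langle F\rangle_{\bJ}=\cZ_M$.

By independence and Proposition~\ref{prop:site}, $\prod_if_i=\E\exp(\frac12\eta^\top V\eta)$ in every degree. Now apply \eqref{eq:wick}. The sum and the expectation can be exchanged, because $\lambda\mapsto\det(I-\lambda\bJ V)^{-\chi/2}$ is holomorphic and bounded, uniformly in $V$, on a disc of radius larger than one. \qed

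\subsection{Proof of Lemma~\ref{lem:circle}}

On the circle we have $|\zeta-1|\ge3$, so $k_r\ge0$. Since $1/(\zeta-1)=\sum_{j\ge1}\zeta^{-j}$, the uniform average of $k_r$ is $1$, and that of $\zeta^jk_r$ is $r$ for every $j\ge1$. Summing the Taylor series of $g$ gives the claim. \qed

\section{Proofs of Results in Section~\ref{sec:theory}}

\subsection{Proof of Theorem~\ref{thm:mixing}}

\paragraph{The chain is well defined.} Put $a_x(v)=\exp\Delta_i^vS(x)$ and $m_x=\E a_x(\xi_i)$, so that $r_i(x,v)=a_x(v)/m_x$. By \eqref{eq:dobrushin},
\begin{equation}\label{eq:weights}
|a_x(v)-1|\le e^{1/10}-1\le0.11,\qquad|m_x|\ge0.89,\qquad|r_i(x,v)|\le5/4.
\end{equation}
Hence Lemma~\ref{lem:circle} applies. Let $\cP_i$ be the Markov operator that updates site $i$, and let $\cP=n^{-1}\sum_i\cP_i$. The law $\nu_{i,x}$ of the new coordinate does not depend on $x_i$.

\paragraph{Contraction.} Let $y=x^{j\leftarrow v'}$ and $i\ne j$, and put $c_i=\sup_v|\Delta_i^v\Delta_j^{v'}S(x)|$. Both $|a_y(v)-a_x(v)|$ and $|m_y-m_x|$ are at most $e^{1/10}c_i$. Therefore
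\[
|r_i(y,v)-r_i(x,v)|\le\frac{|a_y(v)-a_x(v)|+|r_i(x,v)|\,|m_y-m_x|}{|m_y|}\le3c_i.
\]
Since $|k_r-k_{r'}|\le\frac23|r-r'|$, the total variation distance between $\nu_{i,x}$ and $\nu_{i,y}$ is at most $c_i$.

For any bounded measurable $f$,
\[
\cP_if(x)-\cP_if(y)=\int\left\{f(x^{i\leftarrow u})-f(y^{i\leftarrow u})\right\}\nu_{i,x}(du)+\int f(y^{i\leftarrow u})\,(\nu_{i,x}-\nu_{i,y})(du).
\]
The first term has modulus at most $\Lip(f)$. The integrand of the second has a range of diameter at most $\Lip(f)$, so that term has modulus at most $c_i\Lip(f)$. Also, $\cP_jf(x)=\cP_jf(y)$. Using $\sum_{i\ne j}c_i\le1/2$, we obtain
\[
\Lip(\cP f)\le\left(1-\frac1{2n}\right)\Lip(f).
\]

The range of $\cP^mf$ thus has diameter at most $ne^{-m/(2n)}\Lip(f)$. The closed convex hulls of these ranges are nested, so they shrink to a point $c(f)$, and
\begin{equation}\label{eq:limit}
\sup_\Omega|\cP^mf-c(f)|\le ne^{-m/(2n)}\Lip(f),\qquad|c(f)|\le\sup_\Omega|f|.
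\end{equation}

\paragraph{Identification of the limit.} Let $f$ be holomorphic near $\Omega$. Apply Lemma~\ref{lem:circle} to $g(\zeta)=f(x^{i\leftarrow\zeta\xi_i})$, and use $\E r_i(x,\xi_i)=1$. This gives
\[
\cP_if(x)=\frac{\E\left[f(x^{i\leftarrow\xi_i})\exp S(x^{i\leftarrow\xi_i})\right]}{\E\exp S(x^{i\leftarrow\xi_i})}.
\]
The denominator has no zeros on $\Omega$, so $\cP_if$ again extends holomorphically near $\Omega$.

Define $\mu(f)=\E[f(\xi)e^{S(\xi)}]$. Integrating over $\xi_i$ first shows that $\mu(\cP_if)=\mu(f)$. Hence $\mu(\cP^mf)=\mu(f)$ for all $m$, and \eqref{eq:limit} yields $\mu(f)=c(f)\mu(1)$. For $f=e^{-S}$, the left side equals one. It follows that $\mu(1)\ne0$, and then that $c(f)=\pi(f)$ for every holomorphic $f$. \qed

\subsection{Proof of Proposition~\ref{prop:spectral}}

\paragraph{Bounds on the resolvent.} We have $\|\bJ\|\le2\theta$. Each block column of $J^{(\ell)}$ consists of $q$ columns of Euclidean norm at most $\theta$, so
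\[
\sum_i\|\bJ_{ij}\|^2\le4\sum_{\ell=1}^2\sum_i\|J^{(\ell)}_{ij}\|_F^2\le8q\theta^2.
\]
Put $\gamma=1/100$. Since $R\theta\sqrt{8q}\le\gamma$,
\[
\|\bL\|\le\gamma,\qquad\sum_i\|\bL_{ij}\|^2\le\gamma^2,\qquad\bL_{ii}=0.
\]
In particular, $\|\bL X\|\le4\gamma<1$ on $\Omega$, so $S$ is holomorphic near $\Omega$.

For $x\in\Omega$, define $G=G(x)=(I-\bL X)^{-1}\bL$. Its Neumann series shows that
\[
\|G\|\le2\gamma,\qquad G^\top=\chi G,\qquad G=\bL+GX\bL.
\]
For each $j$,
\[
\sum_i\|(GX\bL)_{ij}\|_F^2\le\|G\|^2\sum_l\|x_l\|_F^2\,\|\bL_{lj}\|^2\le64\gamma^4\le\gamma^2.
\]
Consequently,
\begin{equation}\label{eq:G}
\|G_{jj}\|_F\le\gamma,\qquad\sum_i\|G_{ij}\|^2\le4\gamma^2.
\end{equation}

\paragraph{First differences.} We use the inequalities $\|EE'\|_1\le\|E\|_F\|E'\|_F$ and
\begin{equation}\label{eq:logdet}
|\log\det(I-E)|\le\frac{\|E\|_1}{1-\|E\|_1}\qquad(\|E\|_1<1).
\end{equation}
Let $d_i=v-x_i$, so that $\|d_i\|_F\le8$. For any perturbation $X'$, we have $I-\bL(X+X')=(I-\bL X)(I-GX')$. Taking $X'$ supported on block $i$ gives
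\begin{equation}\label{eq:first}
\Delta_i^vS(x)=-\frac\chi2\log\det(I-G_{ii}d_i).
\end{equation}
The branches agree by continuity as $d_i$ is scaled to zero. Since $\|G_{ii}d_i\|_1\le0.08$, inequality \eqref{eq:logdet} gives $\Lip(S)\le1/10$.

\paragraph{Second differences.} Let also $d_j=v'-x_j$ with $j\ne i$. Take $X'$ supported on blocks $i$ and $j$, and apply the Schur complement formula to the resulting $2\times2$ block determinant. This gives
\[
\Delta_i^v\Delta_j^{v'}S(x)=-\frac\chi2\log\det(I-E),\qquad E=(I-G_{jj}d_j)^{-1}G_{ji}d_i(I-G_{ii}d_i)^{-1}G_{ij}d_j.
\]
The branches again agree by continuity. Using $\|G_{ji}\|=\|G_{ij}\|$ and \eqref{eq:G},
\[
\|E\|_1\le\frac{64}{0.92^2}\|G_{ij}\|^2\le76\|G_{ij}\|^2\le0.04.
\]
Thus $|\Delta_i^v\Delta_j^{v'}S(x)|\le40\|G_{ij}\|^2$, uniformly in $v$ and $v'$. By \eqref{eq:G}, the sum over $i\ne j$ is at most $160\gamma^2<1/2$. \qed

\subsection{Proof of Theorem~\ref{thm:disc}}

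In this proof, $C_1,C_2,C_3$ depend only on $D$, $q$ and $\delta$. We compare the coarse model with $M$ slots to the fine model with $2M$ slots, whose objects carry a prime.

\paragraph{A common space.} Define a real isometry $\iota:\C^{Mq}\to\C^{2Mq}$ by $\iota e_{s,a}=(e_{2s-1,a}+e_{2s,a})/\sqrt2$. Then $\iota^\top\bJ'_{ij}\iota=\bJ_{ij}$. The matrices $\widetilde V_i=\iota V_i\iota^\top$ have Frobenius norm at most $R$, and
\[
\det(I-\bJ'\widetilde V)^{-\chi/2}=\det(I-\bJ V)^{-\chi/2},\qquad\E\exp\left(\tfrac12\eta^\top\widetilde V_i\eta\right)=\widetilde f_i(\eta):=f_i(\iota^\top\eta).
\]
So $e^{\Phi_M}$ and $e^{\Phi_{2M}}$ are expectations of the same function $e^{S'}$ under two product laws.

\paragraph{Comparison of the single-site polynomials.} Both $f'_i$ and $\widetilde f_i$ involve only monomials whose fine slots satisfy $s_1<\dots<s_r$. There are at most $(2Mq)^r/r!$ such monomials of degree $r$, and their coefficients have modulus at most $(2M)^{-r/2}D/\delta$.

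Suppose first that $s_1,\dots,s_r$ lie in distinct coarse slots. The two traces that define the coefficients then differ by moving at most $r$ operators $O_{ia}$, each past one factor $\exp(-A_i^{(\ell)}/M)$. Each commutator has norm at most $2\Lambda/M$. The coefficients therefore differ by at most $(2M)^{-r/2}\cdot2rD\Lambda/(\delta M)$.

For all other monomials, the coefficient in $\widetilde f_i$ is zero. There are at most $Mq^2(2Mq)^{r-2}/(r-2)!$ of them. Writing $\|\cdot\|_2$ for the Euclidean norm of the coefficients, we obtain
\begin{equation}\label{eq:coeff}
\sum_{r\ge2}\left\|(f_i'-\widetilde f_i)^{(r)}\right\|_2\le\frac D\delta\sum_{r\ge2}q^{r/2}\left\{\frac{2r\Lambda}{M\sqrt{r!}}+\frac1{2\sqrt{M(r-2)!}}\right\}\le\frac{C_1(1+\Lambda)}{\sqrt M}.
\end{equation}

Next, let $\Gamma^\top=\chi\Gamma$ and $\|\Gamma\|_F\le1$. The Cauchy--Schwarz inequality over pairings gives
\[
\sum_{\mu_1<\dots<\mu_{2p}}\left|\langle\eta_{\mu_1}\cdots\eta_{\mu_{2p}}\rangle_\Gamma\right|^2\le(2p-1)!!\,\frac{(\|\Gamma\|_F^2/2)^p}{p!}\le1.
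\]
Hence $|\langle f'_i-\widetilde f_i\rangle_\Gamma|$ is also bounded by the right side of \eqref{eq:coeff}.

\paragraph{Replacing one site at a time.} Replace $\widetilde V_i$ by $V'_i$ successively for $i=1,\dots,n$. Condition \eqref{eq:dobrushin} concerns only $S'$, so Theorem~\ref{thm:mixing} applies to every intermediate product law. Let $\pi$ be the functional just before the $i$th replacement. Integrating over site $i$ first shows that this replacement multiplies $\E e^{S'}$ by $\pi(h)$, where
\[
h(x)=\frac{\E\exp S'(x^{i\leftarrow V'_i/R})}{\E\exp S'(x^{i\leftarrow\widetilde V_i/R})}=\frac{\langle f'_i\rangle_\Gamma}{\langle\widetilde f_i\rangle_\Gamma},\qquad\Gamma=\frac{G'_{ii}(x^{i\leftarrow0})}R.
\]
The second equality follows from \eqref{eq:first} and \eqref{eq:wick}.

By \eqref{eq:G}, $\|\Gamma\|_F\le1$, and by \eqref{eq:weights}, $|\langle\widetilde f_i\rangle_\Gamma|\ge0.89$. Thus $h$ is holomorphic near $\Omega$, and Theorem~\ref{thm:mixing} gives
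\[
|\pi(h)-1|\le\sup_\Omega|h-1|\le C_2(1+\Lambda)/\sqrt M.
\]

Suppose that the last bound is at most $1/2$. The sum of the principal logarithms of the $n$ ratios is continuous in the couplings, vanishes when the couplings vanish, and exponentiates to $e^{\Phi_{2M}-\Phi_M}$. It therefore equals $\Phi_{2M}-\Phi_M$. This yields
\[
|\Phi_{2M}-\Phi_M|\le C_3n(1+\Lambda)/\sqrt M.
\]
Summing over $M,2M,4M,\dots$ proves the theorem. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

The convergence in Theorem~\ref{thm:disc} is uniform in the couplings. The first assertion thus follows from \eqref{eq:Phi} and $\cZ_M\to\cZ$.

For the second, choose a power of two $M=O(n^2(1+\Lambda)^2/\varepsilon^2)$ such that $|\Phi_M-\Phi|\le\varepsilon/4$. Run the procedure of Section~\ref{sec:chain} with $N_1=\lceil n^2/\varepsilon^2\rceil$ independent runs, each of $m=\lceil2n\log(n/\varepsilon)\rceil$ steps.

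Assume first that the denominators in \eqref{eq:r} are exact. By Theorem~\ref{thm:mixing} and \eqref{eq:Phi}, the mean of each recorded value is within $\varepsilon/10$ of $\Phi_M$. Each recorded value has modulus at most $n/10$. By Chebyshev's inequality, their average is within $\varepsilon/2$ of its mean with probability at least $0.96$. On this event, $|\widehat\Phi-\Phi|\le\varepsilon$.

Now replace each $m_x$ by the average $\widehat m_x$ of $N_2=(100mN_1)^2$ fresh copies of $a_x(\xi_i)$. The bounds \eqref{eq:weights} still hold, so the modified update is well defined. They also give $\E|\widehat m_x-m_x|\le0.11/\sqrt{N_2}$. The ratio \eqref{eq:r} changes by at most $2|\widehat m_x-m_x|$, so each transition changes by at most $1/\sqrt{N_2}$ in total variation. Over all $mN_1$ steps, the success probability decreases by at most $0.01$.

Each evaluation of $S$ is a matrix computation of size $nMq$, and each draw of $\xi_i$ takes polynomial time by Proposition~\ref{prop:site}. The densities of $\zeta$ and of $(\omega_1,\dots,\omega_p)$ are bounded by two, so rejection sampling needs at most two trials on average. The total expected time is polynomial in $n$, $1/\varepsilon$ and $1+\Lambda$. \qed

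\section{Proof of the Result in Section~\ref{sec:applications}}

Note that $c\le\theta$ whenever $\delta\ge1/3$.

For the first assertion of Corollary~\ref{cor:physical}, take $A_i^{(1)}=\beta\{H_i-\lambda_{\min}(H_i)I\}$ and $J^{(1)}=-\beta J$. Let $A^{(2)}=0$, $J^{(2)}=0$ and $B^{(1)}=B^{(2)}=I$. Then $z_i\ge1$, and $\cZ$ is a known multiple of $\Tr e^{-\beta H}$. Theorem~\ref{thm:main} applies with $\delta=1$.

For the second assertion, write $Q=\prod_{i\in I}Q_i$ and put $Q_i'=(2I+Q_i)/3$. Each $Q_i'$ is an even contraction whose expectation in any single-site state has modulus at least $1/3$. Expanding $Q=\prod_i(3Q'_i-2I)$ gives $2^k$ products of the $Q_i'$, with coefficients whose absolute values sum to $5^k$. Each product may be used as $B^{(1)}$ with $\delta=1/3$. Its thermal expectation has modulus at most one and is a ratio of two quantities covered by Theorem~\ref{thm:main}. It suffices to estimate each ratio to relative error $5^{-k}\varepsilon$, with failure probability at most $2^{-k}/10$.

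For $O_{ia}O_{jb}$, let $E$ have the entry $1$ at $(ia,jb)$, the entry $\chi$ at $(jb,ia)$, and zeros elsewhere. Then $\|E\|=1$ and $W(E)=O_{ia}O_{jb}$. Let $\phi(u)$ be the value of $\Phi$ for $J^{(1)}=-\beta J+uE$ in the setting of the first assertion. Since $\theta=10c$ there, $\phi$ is holomorphic and bounded by $n/10$ on $|u|<9c$. By cyclicity of the trace, $\phi'(0)$ is the desired thermal expectation. Cauchy's estimate gives
\[
\frac{\phi(u)-\phi(0)}u=\phi'(0)+O(n|u|/c^2)\qquad\text{for }0<|u|\le c.
\]
Choose $u$ to be a sufficiently small multiple of $c^2\varepsilon/n$, and estimate $\phi(u)$ and $\phi(0)$ to within $\varepsilon|u|/4$.

For the third assertion, take $B^{(1)}=\rho$, $A_i^{(1)}=-\ii tH_i$, $A_i^{(2)}=\ii tH_i$, $J^{(1)}=\ii tJ$ and $J^{(2)}=-\ii tJ$. Expand $Q$ as above, and use each product of the $Q'_i$ as $B^{(2)}$. Each $z_i$ is then either $1$ or the expectation of $Q_i'$ in the state $e^{-\ii tH_i}\rho_ie^{\ii tH_i}$, so $\delta=1/3$ is admissible. Since $H$ is Hermitian, $|\cZ|\le1$, and relative error $5^{-k}\varepsilon$ in each term again suffices. \qed

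\end{document}
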